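# Low-lying zeros beyond the Iwaniec–Luo–Sarnak range for almost all prime levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming GRH, we prove the Katz–Sarnak density conjecture for the newforms of a single prime level $N$, with Fourier support in $(-\frac83,\frac83)$, for all $N$ outside a sparse set. This holds for even and odd holomorphic forms separately, and for Maass forms. For individual levels the previous limit under GRH was $(-2,2)$. In particular, the analytic rank of $J_0(N)$ is at most $(\frac78+\varepsilon)\dim J_0(N)$ for almost all primes $N$.

## 1. Introduction

Let $N$ be prime and $k\ge2$ even. Let $\mathcal H_k^\pm(N)$ be the set of newforms of weight $k$, level $N$ and root number $\epsilon_f=\pm1$. For an even Schwartz function $\phi$ put
$$\mathcal D(f,\phi)=\sum_{\gamma_f}\phi\Big(\frac{\gamma_f\mathcal L}{2\pi}\Big),$$
where $\frac12+i\gamma_f$ runs over the nontrivial zeros of $L(s,f)$ and $\mathcal L=\log(k^2N)$. For Maass forms we take $\mathcal L=\log N$. Katz and Sarnak [KaS] predict that, as $N\to\infty$,
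$$\frac1{|\mathcal H_k^\pm(N)|}\sum_{f\in\mathcal H_k^\pm(N)}\mathcal D(f,\phi)\longrightarrow\widehat\phi(0)+\frac12\phi(0)\mp\frac12\int_{|u|>1}\widehat\phi(u)\,du.\tag{1.1}$$

### Previous results

Iwaniec, Luo and Sarnak [ILS, Theorem 1.1] proved (1.1) under GRH for $\operatorname{supp}\widehat\phi\subset(-2,2)$. They went beyond $2$ only by averaging over the weight and assuming a further conjecture on exponential sums over primes.

Unconditional work on the harmonically weighted family with both signs has approached this range [AAILMZ, DFS]. Čech, Devin, Fiorilli, Matomäki and Södergren [CDFMS] reach $\frac{15}8$ for Maass forms and $2-\frac1{5k-2}$ in weight $k$. They reach $2$ under the Grand Density Conjecture. That conjecture follows from GRH for Dirichlet $L$-functions, a proof of which was announced by Alpöge in November 2026 (see the report in [G, §6.2]). We do not use this announcement.

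Under GRH, larger support is known when the levels are pooled. Baluyot, Chandee and Li [BCL] obtain $(-4,4)$ for a smooth sum over all levels. Chandee, Li and Milinovich [CLM] obtain $(-3,3)$, with the signs separated, for a smooth sum over squarefree levels and $k\ge4$. Both apply the Kuznetsov formula to the sum over the level, so they give no information about individual levels or prime levels. For these, as far as I know, $(-2,2)$ has remained the limit.

### New results

Throughout, **GRH** means the Riemann hypothesis for Dirichlet $L$-functions, for the $L$-functions of holomorphic and Maass newforms of any level and nebentypus, and for symmetric squares of holomorphic newforms.

**Theorem 1.** *Assume GRH. Fix an even $k\ge2$ and $\sigma<\frac83$. There are $\eta>0$ and a set $\mathcal E$ of primes, with $|\mathcal E\cap[1,Q]|\ll Q^{1-\eta}$, such that (1.1) holds for both signs and every $\phi$ with $\operatorname{supp}\widehat\phi\subset[-\sigma,\sigma]$, as $N\to\infty$ through primes outside $\mathcal E$.*

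As in [CDFMS], let $B^*(N)$ be the set of Maass newforms of level $N$, with weights $\omega_f=(\|f\|^2\cosh\pi t_f)^{-1}$. Let $\mathfrak h\not\equiv0$ be even, nonnegative on $\mathbb R$, and holomorphic and rapidly decreasing in $|\Im t|\le14$.

**Theorem 2.** *Assume GRH. Fix $\mathfrak h$ and $\sigma<\frac83$. There is a set $\mathcal E$, sparse in the same sense, such that for every $\phi$ with $\operatorname{supp}\widehat\phi\subset[-\sigma,\sigma]$,*
$$\frac{\sum_{f\in B^*(N)}\omega_f\mathfrak h(t_f)\mathcal D(f,\phi)}{\sum_{f\in B^*(N)}\omega_f\mathfrak h(t_f)}\longrightarrow\widehat\phi(0)+\frac12\phi(0)$$
*as $N\to\infty$ through primes outside $\mathcal E$.*

**Corollary.** *Assume GRH and fix $k$ and $\varepsilon>0$. For some $\eta>0$, all but $O(Q^{1-\eta})$ primes $N\le Q$ have the following properties.*

1. *$L(\frac12,f)\ne0$ for a proportion at least $\frac{169}{256}-\varepsilon$ of $\mathcal H_k^+(N)$.*
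2. *$L'(\frac12,f)\ne0$ for a proportion at least $\frac{247}{256}-\varepsilon$ of $\mathcal H_k^-(N)$.*
3. *The average order of vanishing at $\frac12$, over both signs, is at most $\frac78+\varepsilon$. For $k=2$, the analytic rank of $J_0(N)$ is thus at most $(\frac78+\varepsilon)\dim J_0(N)$.*

The corresponding constants in [ILS] are $\frac9{16}$, $\frac{15}{16}$ and $1$, or slightly better with optimal test functions.

The main input is a theorem on Kloosterman sums. Call a smooth function $J$ on $(0,\infty)$ *admissible* if
$$x^jJ^{(j)}(x)\ll_j(1+x)^j\min(x,x^{-1/2})\qquad(j\ge0).$$
The Bessel function $J_{k-1}$ is admissible. Put
$$\mathcal K_N(m,n)=\sum_{N\mid q}\frac{S(m,n;q)}qJ\Big(\frac{4\pi\sqrt{mn}}q\Big).$$
We write $N\sim Q$ when $N$ is a prime in $(Q,2Q]$.

**Theorem 3.** *Assume GRH. Let $J$ be admissible, $0<\delta\le\frac1{50}$ and $\varepsilon>0$. There is $j_0$ such that the following holds. Let $V_N$ be smooth functions supported in $[1,4]$ with $\|V_N\|_{C^{j_0}}\le1$. If $\ell\le Q^{1/2}$ is a positive integer and $\ell X\le Q^{8/3-\delta}$, then*
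$$\sum_{N\sim Q}\Big|\sum_n\frac{\Lambda(n)}{\sqrt n}V_N\Big(\frac nX\Big)\mathcal K_N(\ell n,1)\Big|\ll\ell\,Q^{1-\delta/4+\varepsilon}.$$

### Method

For $\ell=1$, the argument of [ILS] bounds each inner sum by $X^{1/2}N^{-1+\varepsilon}$. This is the barrier at $X=N^2$.

As in [CDFMS], we start from Heath-Brown's identity [HB]. Cauchy's inequality, Poisson summation and reciprocity then replace a pair of moduli by a new modulus $h$. This step is in the spirit of [IL] and [CIS]. The unknown signs attached to the levels now appear only in character sums modulo $h$.

For characters of large conductor we use a fourth moment and a hyperbolic lattice point count. For characters of small conductor, the sum over $h$ is an inner product of Poincaré series, which GRH bounds through the norm of a combination of Hecke operators. The idea of applying GRH to auxiliary forms of other levels comes from [BCL].

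## 2. Preliminaries

We write $e(x)=e^{2\pi ix}$. The notation $A\lesssim B$ means $A\ll_\varepsilon Q^{O(\varepsilon)}B$ for all small $\varepsilon>0$. Lengths and moduli are at most $Q^{O(1)}$ unless stated otherwise. *Negligible* means $O(Q^{-B})$ with $B$ as large as we please. Fix a smooth $W$ supported in $[1,4]$ with $\sum_{j\in\mathbb Z}W(y/2^j)=1$ for $y>0$.

### Standard estimates

Let $\xi>0$ and $Z=(1+\xi^2)^{1/2}$. Multiply $J(4\pi\xi u)$ by a cutoff and apply Plancherel's theorem to its derivatives in $\log u$. For $u\asymp1$ this gives, up to a negligible error,
$$J(4\pi\xi u)=\int_{|\tau|\le ZQ^\varepsilon}j(\tau)u^{i\tau}d\tau,\qquad\int|j|^2\ll\frac{\xi^2}{Z^3},\qquad\int|j|\lesssim\frac\xi Z.\tag{2.1}$$

Weil's bound gives, for $N$ prime or $N=1$,
$$\mathcal K_N(m,n)\lesssim(m,n)^{1/2}(mn)^{1/4}/N.\tag{2.2}$$

The hybrid large sieve [IK, Chapter 7] states that for $T\gg1$,
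$$\sum_{r\le R}\ \sum_{\chi\bmod r}^*\int_{-T}^T\Big|\sum_{n\le Y}a_n\chi(n)n^{it}\Big|^2dt\ll(R^2T+Y)\sum|a_n|^2.\tag{2.3}$$

We also use [DI, Theorem 9] with the Kim–Sarnak exponent [KiS]; see also [RR, §3.1]. Let $G$ be smooth and supported on $m\asymp M$, $n\asymp D$, $q\asymp Q_1$, where $Q_1\ge\sqrt{MD}$. Suppose that $\partial_m^a\partial_n^b\partial_q^cG\ll M^{-a}D^{-b}Q_1^{-c}$. Then
$$\sum_{N\mid q}\sum_{m,n}\beta_m\alpha_n\frac{S(m,n;q)}qG(m,n,q)\ll Q_1^\varepsilon\Big(\frac{Q_1^2}{MD}\Big)^{7/64}\Big(1+\frac MN\Big)^{1/2}\Big(1+\frac DN\Big)^{1/2}\|\alpha\|_2\|\beta\|_2.\tag{2.4}$$

### Flat sequences

A *Hecke system* of level $L$ is the sequence $\lambda(n)$ of normalized Hecke eigenvalues of a cusp form or a unitary Eisenstein series on $\Gamma_0(L)$, with any nebentypus $\chi$. We set $\lambda(n)=0$ if $(n,L)>1$, and write $\kappa$ for the Casimir eigenvalue. If instead $\lambda$ is a Dirichlet character, put $\kappa=0$. In both cases GRH gives
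$$\sum_{n\le y,\ (n,r)=1}\mu(n)\lambda(n)n^{it}\lesssim y^{1/2}(2+|t|+|\kappa|)^\varepsilon.\tag{2.5}$$
Indeed, the generating series is $1/L(s,\lambda)$ times an Euler product that converges absolutely for $\Re s>\frac12$. So Perron's formula and Littlewood's bound for $1/L$ apply.

**Definition.** Let $\alpha_n\lesssim1$ be supported on $n\asymp D$. We call $\alpha$ *1-flat* if
$$\sum_n\alpha_{gn}\lambda(n)n^{it}\lesssim(D/g)^{1/2}(2+|t|+|\kappa|)^\varepsilon$$
for all $g\ge1$, all real $t$ and all Dirichlet characters $\lambda$. We call it *2-flat* if this also holds for all Hecke systems.

Both properties pass to $\alpha_nn^{iv}$ for $|v|\le Q^{O(1)}$. They also pass to $n\mapsto\alpha_{gn}$, with $D/g$ in place of $D$.

**Lemma 1.** *(i) Let $\mu_1,\mu_2$ be the restrictions of $\mu$ to subintervals of $(D_1,2D_1]$ and $(D_2,2D_2]$. Then $\mu_1$ and $\mu_1*\mu_2$ are 2-flat.*

*(ii) Let $\alpha$ be 1-flat, and let $\nu_m\lesssim1$ be supported on $m\asymp M$. Then $\mathbf 1_{\{\ell\}}*\alpha$ and $M^{-1/2}\,\nu*\alpha$ are 1-flat.*

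*Proof.* (i) It suffices to treat $\mu_1*\mu_2$, since $\mu_2$ may be $\mathbf 1_{\{1\}}$. In $gn=d_1d_2$ write $d_i=u_iv_i$ with $u_i=(d_i,g)$. Then $(v_i,g)=1$ and $n=n_0v_1v_2$, where $n_0=u_1u_2/g$ is an integer prime to $v_1v_2$. We have $\lambda(n_0)\lesssim n_0^{1/2}$ and
$$\lambda(v_1v_2)=\sum_{s\mid(v_1,v_2)}\mu(s)\chi(s)\lambda(v_1/s)\lambda(v_2/s).$$
For a Dirichlet character only $s=1$ is needed. Applying (2.5) twice gives
$$\sum_{u_1,u_2\mid g}\Big(\frac{u_1u_2}g\Big)^{1/2}\sum_{s\le2D_1}\frac1s\Big(\frac{D_1D_2}{u_1u_2}\Big)^{1/2}\lesssim\Big(\frac{D_1D_2}g\Big)^{1/2}.$$

(ii) For fixed $m$, the condition $g\mid am$ means that $g/(g,m)$ divides $a$. The sum over $a$ is therefore $\lesssim(D(g,m)/g)^{1/2}$. Now take $m=\ell$, or sum over $m\asymp M$. ∎

Put $A(\theta)=\sum_n\alpha_ne(n\theta)$ and $A^*=|A|^2+D^{-2}|A'|^2$. For an interval $I$ of length $O(1/D)$, the Sobolev–Gallagher inequality gives
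$$\sup_I|A|^2\ll|I|^{-1}\int_IA^*.\tag{2.6}$$

**Lemma 2.** *If $\alpha$ is 1-flat, then uniformly for $0<\Delta\ll1$,*
$$\sum_{a\bmod r}\int_{-\Delta}^\Delta A^*\Big(\frac ar+\theta\Big)d\theta\lesssim r\Delta D.$$
*In particular, $\sum_{a\bmod r}|A(a/r)|^2\lesssim rD$.*

*Proof.* By orthogonality,
$$\sum_{a\bmod r}\Big|A\Big(\frac ar+\theta\Big)\Big|^2=r\sum_{g\mid r}\frac1{\varphi(r/g)}\sum_{\chi\bmod r/g}\Big|\sum_n\alpha_{gn}\chi(n)e(gn\theta)\Big|^2.$$
Integrate against $w(\theta/\Delta)$, where $w\ge\mathbf 1_{[-1,1]}$ and $\widehat w\in C_c^\infty$. Opening the square produces the kernel $\Delta\widehat w(\Delta D(u'-u))$, where $u=gn/D\asymp1$ and $u'=gn'/D\asymp1$.

Insert smooth cutoffs in $u,u'$ and use the coordinates $\log u$ and $\log(u'/u)$. The kernel is then $\Delta$ times a smooth bump adapted to a box of size $1\times(1+\Delta D)^{-1}$. Its Mellin transform has $L^1$-norm $\lesssim\Delta$, even with the weight $(2+|t|+|t'|)^{2\varepsilon}$. By flatness, each character contributes $\lesssim\Delta D/g$. For $A'/D$, multiply the kernel by $4\pi^2uu'$. ∎

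## 3. Two estimates for reciprocal pairs

Let $H\gg1$ and $P=D+H$. We write $\bar x$ for the inverse of $x$ modulo $h$.

**Lemma 3.** *If $\alpha$ is 1-flat, then*
$$\sum_{0<|h|\ll H}\ \sum_{x\bmod h}^*\int_{y\asymp1}\Big|A\Big(\frac{x-y}h\Big)A\Big(\frac{1/y-\bar x}h\Big)\Big|^2dy\lesssim HPD^2.$$

*Proof.* Increasing $P$ slightly, assume it is an integer at least $2$. For $0\le j<P$ put
$$I_j=[j/P,(j+1)/P),\qquad a_j=\sup_{I_j}|A|^2,\qquad z_j=(j+i)/P.$$
Let $Y(z)=\max_{\gamma\in SL_2(\mathbb Z)}\Im\gamma z\ge\sqrt3/2$.

Let $\theta=(x-y)/h$ and $\theta'=(1/y-\bar x)/h$. The matrix $\gamma=\begin{pmatrix}\bar x&*\\-h&x\end{pmatrix}\in SL_2(\mathbb Z)$ satisfies
$$\gamma\Big(\theta+\frac iP\Big)=\theta'+\frac i{Py(y-ih/P)}.$$
Since $h\ll P$, this point is at bounded hyperbolic distance from $\theta'+i/P$.

Suppose that $\theta\in I_j$ and $\theta'\in I_{j'}$ modulo $1$. Then some matrix in the double coset of $\gamma$ under integer translations moves $z_j$ to within bounded distance of $z_{j'}$. Different pairs $(h,x)$ give different double cosets. The number of such matrices is $O(\sqrt{Y(z_j)Y(z_{j'})})$: there are none unless $Y(z_j)\asymp Y(z_{j'})$, and then there are $O(Y(z_j))$.

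For given $h,x,j$, the set of relevant $y$ has measure $O(H/P)$. So the sum in the lemma is
$$\ll\frac HP\Big(\sum_ja_jY(z_j)^{1/2}\Big)^2.$$

Write $Y(z_j)=P/s_j^2$. Then $s_j=P|rz_j-a|$ for some integers $r\ge1$ and $a$, and $1\le s_j\ll\sqrt P$. If $s_j\le S$, then $r\le S$ and $I_j$ lies within $2S/(rP)$ of $a/r$. By (2.6) and Lemma 2,
$$\sum_{s_j\le S}a_j\lesssim P\sum_{r\le S}r\cdot\frac S{rP}\cdot D\le S^2D.$$
Summing over dyadic $S\ll\sqrt P$ gives $\sum_ja_jY(z_j)^{1/2}\lesssim PD$. ∎

Fix a real function $V\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,8]$. Fix a real even $\omega\in C_c^\infty(\mathbb R)$ such that $\Omega=\widehat\omega^{\,2}$ is at least $1$ on a sufficiently large fixed interval about $0$. Thus $\Omega\ge0$, and $\widehat\Omega=\omega*\omega$ has compact support. Define
$$F_h(x;u,u')=V(u)V(u')\,\widehat\Omega\Big(\frac h{Huu'}\Big)A\Big(\frac{x-u'/u}h\Big)\overline{A\Big(\frac{u/u'-\bar x}h\Big)},\tag{3.1}$$
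$$\widehat F_h(\chi;t,t')=\sum_{x\bmod h}^*\chi(x)\iint F_h(x;u,u')\,u^{-it}u'^{\,it'}\frac{du\,du'}{uu'}.\tag{3.2}$$
These vanish unless $h\ll H$. The next lemma is the only place in the proof of Theorem 3 where 2-flatness is needed.

**Lemma 4.** *Let $\alpha$ be 2-flat, let $\chi$ have modulus dividing $L$, and let $|t|,|t'|\le Q^{O(1)}$. Then*
$$\sum_{h\ne0,\ L\mid h}\frac{\widehat F_h(\chi;t,t')}{|h|}\lesssim P.$$

*Proof.* Let $G=SL_2(\mathbb R)$, $\Gamma=\Gamma_0(L)$, $\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}$ and $U=\mathbf n(\mathbb Z)$. For $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ we use the Haar measure $\mathrm d(a/c)\,\mathrm dc\,\mathrm dd$. For $n\ge1$ and $\psi\in C_c^\infty((0,\infty)\times\mathbb R)$ put
$$\Phi_{n,\psi}(g)=e(na/c)\psi(c,d),\qquad\mathcal P_{n,\psi}(g)=\sum_{\gamma\in U\backslash\Gamma}\bar\chi(d_\gamma)\Phi_{n,\psi}(\gamma g).$$
Then $\mathcal P_{n,\psi}\in L^2(\Gamma\backslash G,\chi)$. When $\chi$ is principal it is orthogonal to the constants.

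*Step 1: unfolding.* Take
$$\psi_t(c,d)=c^{-1}V(c/\sqrt H)(c/\sqrt H)^{-it}\omega(d/c),$$
so that $\|\psi_t\|_2\asymp1$. Unfold $\langle\mathcal P_{n,\psi_t},\mathcal P_{n',\psi_{t'}}\rangle$. Upper triangular matrices contribute $\mathbf 1_{n=n'}\langle\psi_t,\psi_{t'}\rangle$. The other double cosets are represented by $\mathbf n(-\bar x/h)\,w_h\,\mathbf n(-x/h)$, where $w_h=\begin{pmatrix}0&1/h\\-h&0\end{pmatrix}$, $L\mid h$, and $x$ is a unit modulo $h$. Such a double coset contributes
$$\chi(x)\,e\Big(\frac{nx+n'\bar x}h\Big)\int_G\Phi_{n,\psi_t}(g)\overline{\Phi_{n',\psi_{t'}}(w_hg)}\,dg.$$
Denote the entries of $w_hg$ by $a',b',c',d'$. Then
$$\frac ac=-\frac{c'}{hc},\qquad\frac{a'}{c'}=\frac c{hc'},\qquad\frac{d'}{c'}=\frac dc+\frac h{cc'},\qquad dg=\frac{\mathrm dc\,\mathrm dc'\,\mathrm d(d/c)}{|h|}.$$
Integration over $d/c$ gives $\widehat\Omega(h/cc')$. Substitute $c=u\sqrt H$ and $c'=u'\sqrt H$, and put $\mathcal P_t=\sum_n\alpha_n\mathcal P_{n,\psi_t}$. We obtain
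$$\langle\mathcal P_t,\mathcal P_{t'}\rangle=\|\alpha\|_2^2\langle\psi_t,\psi_{t'}\rangle+\sum_{h\ne0,\ L\mid h}\frac{\widehat F_h(\chi;t,t')}{|h|}.$$
It remains to show that $\|\mathcal P_t\|^2\lesssim P$.

*Step 2: Hecke operators.* For $(n,L)=1$ let
$$T_nf(g)=n^{-1/2}\sum_{ad=n}\chi(a)\sum_{b\bmod d}f\Big(n^{-1/2}\begin{pmatrix}a&b\\0&d\end{pmatrix}g\Big).$$
Write $f_m(g)=\int_0^1f(\mathbf n(x)g)e(-mx)dx$. If $(m,n)=1$, only $a=1$ contributes to $(T_nf)_m$, and
$$(T_nf)_m(g)=n^{1/2}f_{mn}(\operatorname{diag}(n^{-1/2},n^{1/2})g).$$
Unfolding $\langle T_nf,\mathcal P_{m,\psi^{(n)}}\rangle$ therefore shows that
$$\mathcal P_{mn,\psi}=T_n^*\mathcal P_{m,\psi^{(n)}},\qquad\psi^{(n)}(c,d)=\sqrt n\,\psi(\sqrt n\,c,\sqrt n\,d).$$

Factor each index in $\mathcal P_t$ as $mn$ with $m\mid L^\infty$ and $(n,L)=1$. There are $\lesssim1$ values of $m$, so we may fix one. Then $\psi_t^{(n)}$ is supported on $c\asymp c_0=(Hm/D)^{1/2}$. Choose $V_1\in C_c^\infty(0,\infty)$ with $V_1(c/c_0)=1$ on this range, and put
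$$\vartheta_s(c,d)=c^{-1+is}V_1(c/c_0)\omega(d/c).$$
Write $V(u)=\int v(r)u^{ir}dr$ with $v$ rapidly decreasing. Then
$$\sum_{(n,L)=1}\alpha_{mn}\mathcal P_{mn,\psi_t}=\int v(s+t)H^{-is/2}\Big(\sum_{(n,L)=1}\alpha_{mn}n^{is/2}T_n^*\Big)\mathcal P_{m,\vartheta_s}\,ds.\tag{3.3}$$

*Step 3: norms.* A unimodular plane lattice has $O(1+c_0^2)$ primitive vectors of length $O(c_0)$. So at each point at most that many terms of $\mathcal P_{m,\vartheta_s}$ are nonzero. Cauchy's inequality and unfolding give
$$\|\mathcal P_{m,\vartheta_s}\|^2\ll1+c_0^2.$$
The same argument bounds the norm of its image under the Casimir operator by $(Q(1+|s|))^{O(1)}$.

On the complement of the constants, the joint spectrum of the $T_n^*$ and the Casimir operator consists of Hecke systems [GJ]. By 2-flatness, the operator in (3.3) acts on each by a scalar $\lesssim(D/m)^{1/2}(2+|s|+|\kappa|)^\varepsilon$. Hölder's inequality in the spectral measure, together with the Casimir bound, absorbs the factor $|\kappa|^\varepsilon$. So the squared norm of (3.3) is
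$$\lesssim\frac Dm(1+c_0^2)\le D+H.\qquad∎$$

## 4. Bilinear sums

Let $\alpha_n,\beta_m\lesssim1$ be supported on $n\asymp D$ and $m\asymp M$, with $MD\ll Q^{8/3}$. Put
$$\mathcal B=\frac1{\sqrt{MD}}\sum_{N\sim Q}\Big|\sum_{m,n}\beta_m\alpha_n\mathcal K_N(m,n)\Big|.$$
Call $\beta$ *smooth* if $\beta_m=G(m/M)$ with $G$ supported on $u\asymp1$ and $G^{(j)}\ll_jQ^{(j+1)\varepsilon}$.

**Proposition 5.** *If $\beta$ is smooth, $\alpha$ is 1-flat and $D\ll Q^2$, then $\mathcal B\lesssim D^{1/2}$.*

**Proposition 6.** *If $\alpha$ is 2-flat and $M,D\ll Q^2$, then*
$$\mathcal B\lesssim M^{1/2}+(D^2M)^{1/4}+Q^{1/3}(MD)^{1/4}+Q^{199/200}.$$

For both proofs, replace the absolute values by coefficients $\rho_N$ of modulus $1$. Write $q=cN$ and split $c$ dyadically, so that $\mathcal B=\sum_C\mathcal B_C$. Put
$$Q_1=CQ,\qquad b_q=\frac{Q_1}q\sum_{cN=q}\rho_NW(c/C),\qquad\xi=\frac{\sqrt{MD}}{Q_1},\qquad Z=(1+\xi^2)^{1/2}.$$
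Then $b_q\lesssim1$ is supported in $[Q_1,8Q_1]$. Let $A_\tau$ and $G_\tau$ be the exponential sums with coefficients $\alpha_nn^{i\tau/2}$ and $\beta_mm^{i\tau/2}$. By (2.1), up to a negligible error,
$$\mathcal B_C=\frac1{Q_1\sqrt{MD}}\int_{|\tau|\le ZQ^\varepsilon}j(\tau)\xi^{-i\tau}\sum_qb_qq^{-i\tau}\sum_{a\bmod q}^*G_\tau\Big(\frac aq\Big)A_\tau\Big(\frac{\bar a}q\Big)d\tau.\tag{4.1}$$

### Proof of Proposition 5

By Weil's bound, the terms with $C>Q^{10}$ contribute $O(1)$ in total. For the others, take $0<|a|\le q/2$ in (4.1). By Poisson summation, $G_\tau(a/q)$ is negligible unless
$$|a|\le a_0:=Q^{3\varepsilon}Q_1Z/M.$$
We may assume $a_0\ge1$, which implies $M\ll Q_1^2$. The additive large sieve then gives
$$\sum_q\sum_a^*|G_\tau(a/q)|^2\lesssim Q_1^2M.$$

Now fix $a$ and use $\bar a/q\equiv-\bar q/a+1/(aq)\pmod1$. As $q$ runs over a residue class modulo $|a|$, the numbers $1/(aq)$ have size $O(1/(|a|Q_1))$ and spacing $\gg Q_1^{-2}$. Since $D\ll Q_1^2$, (2.6) and Lemma 2 give
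$$\sum_q|A_\tau(\bar a/q)|^2\lesssim Q_1^2\cdot|a|\cdot\frac1{|a|Q_1}\cdot D=Q_1D.$$
By Cauchy's inequality,
$$\mathcal B_C\lesssim\frac{\xi/Z}{Q_1\sqrt{MD}}(Q_1^2M)^{1/2}(a_0Q_1D)^{1/2}\lesssim(D/Z)^{1/2}.\qquad∎$$

### Proof of Proposition 6

First suppose $C>Q^{99/100}$. We have $\xi\ll Q^{1/3}/C$ and $(1+M/Q)(1+D/Q)\ll Q$. Applying (2.4) for each $N$ gives $\mathcal B_C\ll Q^{3/2}\xi^{25/32}(CQ)^\varepsilon$. The sum over these $C$ is $O(Q^{99/100})$.

From now on let $C\le Q^{99/100}$, and put
$$H=Q_1^2/M,\qquad P=D+H.$$
Then $\xi^2=D/H$ and $Z^2=P/H$.

**Step 1: Cauchy's inequality.** For $g\ge1$ let
$$\mathcal T_g(\tau)=\sum_{m\in\mathbb Z}\Omega\Big(\frac{g^2m}M\Big)\Big|\sum_qb_{gq}q^{-i\tau}\sum_{a\bmod q}^*e\Big(\frac{am}q\Big)A_\tau\Big(\frac{\bar a}q\Big)\Big|^2\ge0.$$
Put $Z_1=ZQ^\varepsilon$, and let $\langle\cdot\rangle$ denote integration against $Z_1^{-1}\Omega(\tau/Z_1)d\tau$. Cauchy's inequality in $m$ and $\tau$, with (2.1), gives $|\mathcal B_C|^2\lesssim\langle\mathcal T_1\rangle/(Q_1^2P)$. By positivity,
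$$|\mathcal B_C|^2\lesssim\frac\Sigma{HP},\qquad\Sigma=\frac1M\sum_{g\ge1}g^2\langle\mathcal T_g\rangle.\tag{4.2}$$
The terms with $g>1$ are included to remove a coprimality condition below.

**Step 2: Poisson summation and reciprocity.** Poisson summation in $m$ gives
$$\frac{g^2}M\mathcal T_g=\sum_{q,q'}b_{gq}\overline{b_{gq'}}\Big(\frac{q'}q\Big)^{i\tau}\sum_{a\bmod q}^*\ \sum_{\substack{a'\in\mathbb Z\\(a',q')=1}}A_\tau\Big(\frac{\bar a}q\Big)\overline{A_\tau\Big(\frac{\bar a'}{q'}\Big)}\,\widehat\Omega\Big(\frac{Mh}{g^2qq'}\Big),$$
where $h=a'q-aq'$. By Lemma 2, the terms with $h=0$ contribute to $\Sigma$ the amount
$$\Sigma_0=\widehat\Omega(0)\sum_q|b_q|^2\Big\langle\sum_{a\bmod q}|A_\tau(a/q)|^2\Big\rangle\lesssim Q_1^2D.\tag{4.3}$$

Let $h\ne0$. Complete the columns $(a,q)^T$ and $(a',q')^T$ to matrices $\gamma,\gamma'\in SL_2(\mathbb Z)$ with lower right entries $\bar a,\bar a'$. Write $\gamma^{-1}\gamma'=\begin{pmatrix}x&*\\-h&\bar x\end{pmatrix}$. Then $q'=xq-h\bar a$ and $q=\bar xq'+h\bar a'$. That is,
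$$\frac{\bar a}q=\frac{x-q'/q}h,\qquad\frac{\bar a'}{q'}=\frac{q/q'-\bar x}h.$$
For fixed $q,q',h$, the map $(a,a')\mapsto x\bmod h$ is a bijection onto the units $x$ satisfying
$$q'\equiv xq\pmod h,\qquad\big(q,(xq-q')/h\big)=1.$$
To invert it, put $\bar a=(xq-q')/h$, which determines $a\bmod q$, and then put $(a',q')^T=\gamma(x,-h)^T$.

Every solution of the congruence is uniquely $g$ times a solution that satisfies the coprimality condition. Summing over $g$ therefore gives
$$\Sigma-\Sigma_0=\sum_{h\ne0}\ \sum_{x\bmod h}^*\ \sum_{q'\equiv xq\ (h)}b_q\overline{b_{q'}}\,E_h\Big(x;\frac q{Q_1},\frac{q'}{Q_1}\Big).$$
Here $E_h=\langle(u'/u)^{i\tau}F_{h,\tau}\rangle$, and $F_{h,\tau}$ is (3.1) formed with $A_\tau$.

**Step 3: characters.** The congruence forces $(q,h)=(q',h)$; call this number $d$. Put
$$B_d(\chi,t)=\sum_qb_{dq}\chi(q)(dq/Q_1)^{it},$$
and define $\widehat E_h$ as in (3.2). Orthogonality and Mellin inversion give
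$$\Sigma-\Sigma_0=\frac1{4\pi^2}\sum_{h\ne0}\sum_{d\mid h}\frac1{\varphi(|h|/d)}\sum_{\chi\bmod|h|/d}\iint B_d(\chi,t)\overline{B_d(\chi,t')}\,\widehat E_h(\chi;t,t')\,dt\,dt'.\tag{4.4}$$

We claim that the integral is negligible outside the region
$$|t-t'|\le Q^\varepsilon,\qquad|t|,|t'|\le Q^{2\varepsilon}\sqrt{PH}/|h|.\tag{4.5}$$
Indeed, put $v=\log(u'\sqrt n/(u\sqrt{n'}))$. The $(n,n')$ term of $E_h$ depends on $u,u'$ through
$$V(u)V(u')\,\widehat\Omega\Big(\frac h{Huu'}\Big)\,\widehat\Omega\Big(\frac{Z_1v}{2\pi}\Big)\,e\Big(-\frac{2\sqrt{nn'}\cosh v}h\Big).$$
Derivatives along the rays $u'/u=\text{const}$ are bounded, which gives the first condition.

For the second, let $T=\sqrt{PH}/|h|$, so that $T\gg Z$. On the support we have $v\ll1/Z$. So the first $v$-derivative of the phase is $O(D/(Z|h|))=O(T)$, and the higher ones are $O(D/|h|)=O(T^2)$. Each differentiation thus costs $O(TQ^\varepsilon)$, and integration by parts proves the claim.

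Let $R\ge1$. Split (4.4) as $\Sigma_{\le R}+\Sigma_{>R}$ according to the conductor $r$ of $\chi$. Let $\chi^*$ be the primitive character inducing $\chi$.

**Step 4: small conductors.** Insert the identities
$$B_d(\chi,t)=\sum_{g\mid h/d}\mu(g)\chi^*(g)B_{dg}(\chi^*,t),\qquad\frac1{\varphi(|h|/d)}=\frac d{|h|}\sum_{l\mid h/d}\frac{\mu^2(l)}{\varphi(l)}.$$
Use $g'$ for the corresponding divisor in the second factor $B_d$. The only remaining condition on $h$ is divisibility by $L=d[r,g,g',l]$. We may assume $L\ll H$ and $(gg',r)=1$.

Restrict the integrals to (4.5) with $|h|$ replaced by $L$, and move the sum over $h$ inside. Since
$$\widehat E_h(\chi^*;t,t')=\langle\widehat F_{h,\tau}(\chi^*;t+\tau,t'+\tau)\rangle,$$
Lemma 4 bounds that sum by $\lesssim P$.

Now $L\ge drg$. Applying (2.3) on dyadic ranges of $r$ gives
$$\sum_{r\le R}\ \sum_{\chi^*\bmod r}^*\int|B_{dg}(\chi^*,t)|^2dt\lesssim\frac{(Q_1+R\sqrt{PH})Q_1}{(dg)^2},$$
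with the stated restrictions on $r$ and $t$. The same holds for $g'$. By Cauchy's inequality,
$$\Sigma_{\le R}\lesssim P(Q_1+R\sqrt{PH})Q_1\sum_{d,g,g',l\ll H}\frac1{dgg'\varphi(l)}\lesssim P(Q_1+R\sqrt{PH})Q_1.\tag{4.6}$$

**Step 5: large conductors.** Here $\chi$ is nonprincipal. Put $\Pi(\chi^*,t)=\sum_{N\sim Q}\rho_N(Q/N)\chi^*(N)N^{it}$. We claim that
$$B_d(\chi,t)\lesssim(C/d)^{1/2}\big(|\Pi(\chi^*,t)|+Q^{1/2}\big).\tag{4.7}$$

Write $dq=cN$. If $N\nmid h$, then $d\mid c$ and the sum factors. The sum over $N$ is $\Pi(\chi^*,t)+O(1)$. The smooth character sum over $c/d$ is $\lesssim(C/d)^{1/2}$ by GRH.

There are $O(1)$ primes $N\sim Q$ dividing $h$. If such an $N$ does not divide $d$, then $\chi(q)=0$. If it divides $d$, we have a smooth character sum of length $CN/d$, which is $\lesssim(CN/d)^{1/2}$. This proves (4.7).

Apply Cauchy's inequality to (4.4) to get $|\Sigma_{>R}|^2\lesssim S_1S_2$. By Plancherel's theorem and Lemma 3, the first factor is
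$$S_1=\sum_h\frac1{\varphi(|h|)}\sum_{\chi\bmod|h|}\iint|\widehat E_h(\chi;t,t')|^2dt\,dt'\lesssim HPD^2.$$
With $t$ restricted by (4.5), the second factor is
$$S_2=\sum_{0<|h|\ll H}\sum_{d\mid h}\frac{d^2}{|h|}\sum_{\substack{\chi\bmod|h|/d\\r>R}}\int|B_d(\chi,t)|^4dt.$$
Insert (4.7) and sum over the multiples $h$ of $r$. This gives
$$S_2\lesssim C^2\sum_{R<r\ll H}\frac1r\sum_{\chi^*\bmod r}^*\int_{|t|\le Q^{2\varepsilon}P/r}\big(|\Pi(\chi^*,t)|^4+Q^2\big)dt.$$
Applying (2.3) to $\Pi^2$ on dyadic ranges of $r$ gives $S_2\lesssim C^2Q^2(P+Q^2/R)$. Hence
$$\Sigma_{>R}\lesssim\sqrt{HP}\,DQ_1(P+Q^2/R)^{1/2}.\tag{4.8}$$

**Step 6: conclusion.** Insert (4.3), (4.6) and (4.8) into (4.2), using $Q_1^2=HM$. We find
$$|\mathcal B_C|^2\lesssim M+R\sqrt{PM}+D\sqrt M+DQ\sqrt{M/(PR)}.$$
Choose $R=1+(DQ/P)^{2/3}$. Since $P\ge D$ and $\sqrt{PM}\le\sqrt{MD}+CQ$, we get
$$|\mathcal B_C|^2\lesssim M+D\sqrt M+Q^{2/3}\sqrt{MD}+CQ.\qquad∎$$

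## 5. Proof of Theorem 3

Möbius inversion of Selberg's identity $S(m,n;q)=\sum_{g\mid(m,n,q)}gS(mn/g^2,1;q/g)$ gives
$$\mathcal K_N(mn,1)=\sum_{g\mid(m,n)}\mu(g)\,\mathcal K_{N/(N,g)}(m/g,n/g).$$
Consider $\mathcal B$ with $\mathcal K_N(mn,1)$ in place of $\mathcal K_N(m,n)$. Replacing $N/(N,g)$ by $N$ affects only pairs with $N\mid(m,n)$. By (2.2), this costs $\lesssim MD/Q^2\ll Q^{2/3}$. Each $g$ then contributes $1/g$ times a sum of the original kind, with lengths $M/g$ and $D/g$. So Propositions 5 and 6 also hold for $\mathcal K_N(mn,1)$, with an extra term $Q^{2/3}$.

Put $Y=\ell X\le Q^{8/3-\delta}$ and $M_0=Q^{2/3-\delta/2}$. In $\Lambda=\mu*\log$, split the variable $m_1$ of the logarithm into smooth dyadic ranges $m_1\asymp M_1$. When $M_1<M_0$, also insert Heath-Brown's identity
$$\mu=2\mu_U-\mu_U*\mu_U*1,\qquad\mu_U=\mu\mathbf 1_{[1,U]},\qquad U=2\sqrt X.$$
This is valid on $[1,4X]$. Split the Möbius variables into sharp dyadic ranges $d_i\asymp D_i$. Split the variable of the factor $1$ into smooth ranges $m_2\asymp M_2$. Discard the pieces that miss the support of $V_N(n/X)$.

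By Mellin inversion,
$$n^{-1/2}V_N(n/X)=(\ell/Y)^{1/2}\int v_N(t)n^{it}dt,$$
where $v_N(t)\ll(1+|t|)^{-j_0}$ uniformly in $N$. For large $j_0$ we may restrict to $|t|\le Q^\varepsilon$ and absorb $n^{it}$ into the coefficients. It now suffices to bound the sum $\mathcal B$ attached to each piece by $\lesssim\ell^{1/2}Q^{1-\delta/4}$. Lemma 1 supplies the flatness in each of the following cases.

**Case 1: $M_1\ge M_0$.** Apply Proposition 5 with $m_1$ as the smooth variable. Here $D\ll Y/M_0\le Q^{2-\delta/2}$, so $\mathcal B\lesssim Q^{1-\delta/4}$.

**Case 2: $M_1<M_0$, with one Möbius variable or with $D_1D_2\ge Q^{2/3}$.** If there are two Möbius variables, assume $D_1\ge D_2$. Take $\alpha=\mu_1$ if there is only one, or if $D_1\ge Q^{2/3}$. Otherwise take $\alpha=\mu_1*\mu_2$. Put all remaining factors, including $\ell$, into $\beta$. In every instance
$$D\ll Q^{4/3},\qquad M\ll Q^{2-\delta},\qquad MD\ll Q^{8/3-\delta}.$$
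Proposition 6 gives $\mathcal B\lesssim Q^{1-\delta/4}$.

**Case 3: $M_1<M_0$, with two Möbius variables and $D_1D_2<Q^{2/3}$.** Take $m_2$ as the smooth variable, and let $\alpha$ be the convolution of the remaining factors. Then $M_1^{-1/2}\alpha$ is 1-flat, of length $D=\ell D_1D_2M_1\le Q^2$. Proposition 5 gives
$$\mathcal B\lesssim(M_1D)^{1/2}+Q^{2/3}\ll\ell^{1/2}Q^{1/3}M_0=\ell^{1/2}Q^{1-\delta/2}.\qquad∎$$

## 6. Holomorphic forms

Take $J=J_{k-1}$, and let $\omega_f$ be the Petersson weights. Sums over $f$ run over the newforms of both signs. We use the following facts from [ILS, §§2–4].

* We have $\epsilon_f=-i^k\sqrt N\lambda_f(N)$ and $|\mathcal H_k^\pm(N)|\sim(k-1)N/24$.
* For $N\nmid n$ and $m\in\{1,N\}$,
$$\sum_f\omega_f\lambda_f(n)\lambda_f(m)=\mathbf 1_{m=n}+2\pi i^{-k}\mathcal K_N(n,m)+\sum_gc_g(m,N)\lambda_g(n).\tag{6.1}$$
Here $g$ runs over the eigenforms of level $1$ and weight $k$, and $c_g(m,N)\ll1/N$.
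* There is $\kappa_N\sim(k-1)N/12$ such that, under GRH,
$$\frac1{\kappa_N}=\omega_f\Big(\sum_{\ell\le L_0}\frac{\lambda_f(\ell^2)}\ell+O(L_0^{-1/2}Q^\varepsilon)\Big).\tag{6.2}$$
* Under GRH, uniformly in $f$,
$$\mathcal D(f,\phi)=\widehat\phi(0)+\frac12\phi(0)-\frac2{\mathcal L}\sum_{p\ne N}\frac{\lambda_f(p)\log p}{\sqrt p}\widehat\phi\Big(\frac{\log p}{\mathcal L}\Big)+o(1).\tag{6.3}$$

Write $P_f(X,V)=\sum_p\lambda_f(p)p^{-1/2}(\log p)V(p/X)$. GRH gives $P_f(X,V)\lesssim1$, also for the forms of level $1$.

The root number term is handled by the calculation of [ILS] together with the large sieve.

**Proposition 7.** *Let $Q^{3/2}\ll X\le Q^{8/3}$ and $\ell\le Q^{1/100}$, and let $V_N$ be as in Theorem 3. Then*
$$\sum_{N\sim Q}\Big|\sum_f\omega_f\epsilon_f\lambda_f(\ell^2)P_f(X,V_N)-\frac{\mathbf 1_{\ell=1}}2\int V_N(y)\frac{dy}y\Big|\lesssim Q^{15/16}.$$

*Proof.* Use (6.1) with $n=p\ell^2$ and $m=N$. The forms of level $1$ contribute $\lesssim Q^{1/2}$ in total. We have $S(n,N;cN)=-S(n\bar N,1;c)$ if $N\nmid c$, and this sum vanishes if $N\mid c$. By Weil's bound, the terms with $p\mid c$ or $c>Q^{10}$ contribute $O(1)$ in total.

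Expanding the remaining terms in characters gives
$$\frac{2\pi}{\sqrt N}\sum_{c\le Q^{10}}\sum_{\chi\bmod c}\frac{\chi(N)G_\chi(1)G_\chi(\ell^2)}{c\varphi(c)}\sum_p\frac{\bar\chi(p)\log p}{\sqrt p}V_N\Big(\frac pX\Big)J\Big(\frac{4\pi\ell\sqrt{p/N}}c\Big),$$
where $G_\chi(a)=\sum_{x\bmod c}\chi(x)e(ax/c)$. If $\chi$ has conductor $r$, then $|G_\chi(a)|\le a\sqrt r$. For principal $\chi$, subtract from the prime sum the integral given by the prime number theorem.

*The remainder.* Take $c\asymp C$ and $\xi=\ell\sqrt{X/Q}/C$. Separate variables by (2.1) and Mellin inversion of $V_N$, keeping a fixed cutoff on $p\asymp X$. This introduces a factor $\lesssim\min(1,\xi)$. Each prime sum is now independent of $N$, and is $\lesssim1$ by GRH.

Replace $\chi(N)$ by $\chi^*(N)$. Each primitive character then has total coefficient $\lesssim\sum_{c\asymp C,\ r\mid c}\ell^2r/C^2\ll\ell^2/C$. By the dual large sieve, the sum of absolute values over $N$ is $\lesssim\ell^2Q^{1/2}(Q+C^2)^{1/2}$. The replacement affects only terms with $N\mid c$, which contribute the smaller amount $\lesssim\ell^2C$. So the remainder is
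$$\lesssim Q^{-1/2}\min(1,\xi)\,\ell^2(Q+C\sqrt Q)\ll\ell^3Q^{5/6}.$$

*The main term.* In the subtracted integrals, restore the terms with $N\mid c$ or $c>Q^{10}$, at total cost $O(1)$. Put $\widetilde V_N(s)=\int V_N(y)y^{s-1}dy$. By the Mellin transform of $J_{k-1}$, the main term is
$$\frac1{2\ell}\cdot\frac1{2\pi i}\int_{(3/2)}\frac{\Gamma(\frac{k-w}2)}{\Gamma(\frac{k+w}2)}\big(2\pi\ell\sqrt{X/N}\big)^w\,\widetilde V_N(w/2)\,\mathcal Z_\ell(w)\,dw,$$
where
$$\mathcal Z_\ell(w)=\zeta(1+w)\prod_{p\mid\ell}(1-p^{-w})(1-p^{-1-w})\prod_{p\nmid\ell}\Big(1+\frac{p^{-w}-p^{-2w}}{p(p-1)}\Big).$$
Move the line to $\Re w=-\frac14$. There is a pole only when $\ell=1$, at $w=0$, and it contributes $\frac12\widetilde V_N(0)$. The new integral is $\lesssim(X/N)^{-1/8}\ll Q^{-1/16}$. ∎

### Proof of Theorem 1

We may assume $\sigma=\frac83-2\delta$ with $0<\delta\le\frac1{50}$. Let $Q$ be a power of $2$. For $N\sim Q$ put
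$$E(N)=\sup_{\pm,X,V}\Big|\frac1{\kappa_N}\sum_f(1\pm\epsilon_f)P_f(X,V)\mp\frac12\int V(y)\frac{dy}y\Big|.$$
Here $X$ runs over the powers of $2$ in $[Q^{3/2}/4,(2k^2Q)^\sigma]$, and $V$ runs over the functions allowed in Theorem 3.

Use (6.2) with $L_0=Q^{\delta/16}$. Proposition 7 treats the terms containing $\epsilon_f$. For the others use (6.1) and Theorem 3, with $\ell^2$ in place of $\ell$. By (2.2), the higher prime powers in Theorem 3 contribute $\lesssim Q^{2/3}$.

Both results allow $V$ to depend on $N$, and there are $O(\log Q)$ values of $X$. Hence
$$\sum_{N\sim Q}E(N)\lesssim L_0^2Q^{1-\delta/4}+Q^{15/16}+QL_0^{-1/2}\ll Q^{1-\delta/32}.$$
Fix $\varepsilon$, and with it $j_0$, so that the left side is $O(Q^{1-\delta/40})$. Let $\mathcal E$ consist of the primes $N\sim Q$ with $E(N)>Q^{-\delta/80}$, as $Q$ runs over the powers of $2$. This set has the required size, with $\eta=\delta/80$.

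Write $\phi=\phi_1+\phi_2$, with $\widehat\phi_1$ supported in $(-2,2)$ and $\widehat\phi_2$ supported in $\frac32\le|u|\le\sigma$. For $\phi_1$, (1.1) is [ILS, Theorem 1.1].

For $\phi_2$, split the prime sum in (6.3) using $V(y)=W(y)\widehat\phi_2(\log(Xy)/\mathcal L)$. These functions have $C^{j_0}$-norm $O_\phi(1)$. So for $N\notin\mathcal E$, the average of $\mathcal D(f,\phi_2)$ over $\mathcal H_k^\pm(N)$ is
$$\frac12\phi_2(0)\mp\int_0^\infty\widehat\phi_2(u)\,du+o(1).$$
This is (1.1) for $\phi_2$. ∎

### Proof of the Corollary

Take $\phi=\widehat g^{\,2}$, where $g$ is smooth, real and even, is supported in $(-\frac43,\frac43)$, and has $\int g=1$. Then $\phi\ge0$ and $\phi(0)=1$. Under GRH it follows that $\operatorname{ord}_{s=1/2}L(s,f)\le\mathcal D(f,\phi)$.

Let $g$ tend to $\frac38\mathbf 1_{[-4/3,4/3]}$ in $L^2$. The right side of (1.1) tends to $\frac38+\frac12\mp\frac{25}{128}$. This is $\frac{87}{128}$ for even forms and $\frac{137}{128}$ for odd forms, and the mean of the two is $\frac78$.

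An even form with $L(\frac12,f)=0$ vanishes to order at least $2$. An odd form vanishes to order at least $1$, and to order at least $3$ if $L'(\frac12,f)=0$. The exceptional proportions are therefore at most $\frac{87}{256}+\varepsilon$ and $\frac9{256}+\varepsilon$. ∎

## 7. Maass forms: proof of Theorem 2

Take
$$J(x)=\frac{2i}\pi\int_{\mathbb R}\mathfrak h(t)J_{2it}(x)\frac{t\,dt}{\cosh\pi t}.$$
This function is admissible. For $x\ge1$, use $J_{2it}^{(j)}(x)\ll_j(1+|t|)^{O_j(1)}x^{-1/2}\cosh\pi t$. For $x\le1$, move the contour to $\Im t=-1$. The residue is a multiple of $J_1(x)$. By the power series for $J_{2it}$, the new integral and all its derivatives in $\log x$ are $O(x^2)$.

By [CDFMS, §2], the total weight $\sum_f\omega_f\mathfrak h(t_f)$ tends to a positive constant, and
$$\mathcal D(f,\phi)=\widehat\phi(0)+\frac12\phi(0)-\frac2{\mathcal L}\sum_n\frac{\Lambda(n)\lambda_f(n)}{\sqrt n}\widehat\phi\Big(\frac{\log n}{\mathcal L}\Big)+O\Big(\frac{\log(2+|t_f|)}{\mathcal L}\Big).$$
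The error term has weighted average $O(1/\mathcal L)$. For $n>1$ with $N\nmid n$, the Kuznetsov formula gives
$$\sum_{f\in B^*(N)}\omega_f\mathfrak h(t_f)\lambda_f(n)=\mathcal K_N(n,1)-\sum_{g\in B^*(1)}c_g(N)\mathfrak h(t_g)\lambda_g(n)-c(N)\int_{\mathbb R}\frac{\mathfrak h(t)\sum_{ab=n}(a/b)^{it}}{\zeta_N(1+2it)\zeta_N(1-2it)}\,dt.$$
Here $c_g(N)\ll\omega_g/N$, $c(N)\ll1/N$, and $\zeta_N$ is $\zeta$ without its Euler factor at $N$.

Sum this against $\Lambda(n)n^{-1/2}V_N(n/X)$, with $X\le(2Q)^\sigma$. For each $N$ the secondary terms are bounded as follows.

* Powers of $N$ contribute $\lesssim1/Q$ to both the newform sum and the Kloosterman term, by $|\lambda_f(N)|=N^{-1/2}$ and (2.2).
* The forms of level $1$ contribute $\lesssim X^{7/64}/Q$, by GRH and the Kim–Sarnak bound for higher prime powers.
* In the Eisenstein term, higher prime powers contribute $\lesssim1/Q$. For primes, move the integral containing $p^{\pm it}$ to $\Im t=\pm(\frac14-\varepsilon)$. By RH the contribution is $\lesssim X^{1/4}/Q$.

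All three are $\lesssim Q^{-1/3}$. With $\sigma=\frac83-2\delta$ as before, Theorem 3 gives
$$\sum_{N\sim Q}\Big|\sum_{f\in B^*(N)}\omega_f\mathfrak h(t_f)\sum_n\frac{\Lambda(n)\lambda_f(n)}{\sqrt n}V_N\Big(\frac nX\Big)\Big|\lesssim Q^{1-\delta/4}.$$
Define $\mathcal E$ as in §6, now using all dyadic $X\le(2Q)^\sigma$. For $N\notin\mathcal E$, the sum over $n$ in the explicit formula has weighted average $o(1)$. ∎
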